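\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sH}{\mathrm{H}}

\begin{document}

\title[Almost bi-Lipschitz isomorphisms of Bernoulli shifts]{Bernoulli shifts with bases of equal entropy are almost bi-Lipschitz isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bernoulli shift, finitary isomorphism, Ornstein, d-bar distance, H\"older, noise stability}
\subjclass[2020]{37A35}

\begin{abstract}
Over every countably infinite group, two Bernoulli shifts with finite bases of equal Shannon entropy admit a finitary isomorphism that barely propagates errors. In either direction, corrupting a fraction $\delta$ of the input in any invariant way changes at most a fraction $C\delta\log^A(1/\delta)$ of the output, where $A$ is an absolute constant. Thus the isomorphism in the theorems of Ornstein and Seward can be made bi-H\"older of every exponent below $1$. For every group, exponent $1$ is impossible in general. We also extend the result to countable bases, under a tail condition that is necessary over sofic groups.
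\end{abstract}
\maketitle

\section{Introduction}

Fix a countably infinite group $G$ and a countable probability space $(L,\lambda)$, all of whose points have positive mass. The group acts on $L^G$ by $(g\cdot x)(t)=x(g^{-1}t)$, and with the measure $\lambda^G$ this action is the \emph{Bernoulli shift} with base $(L,\lambda)$. The \emph{information} of the base is the random variable $\ell\mapsto-\log\lambda(\ell)$, and its mean is the Shannon entropy $\sH(L,\lambda)$.

Ornstein proved that bases of equal entropy give isomorphic shifts over $\Z$ \cite{O}. After work of Stepin \cite{St}, Ornstein and Weiss \cite{OW}, and Bowen \cite{B12}, Seward obtained this for every $G$ \cite{S}. The converse holds for sofic groups \cite{B10}, though an example of Burton, reported in \cite{CS}, shows that it can fail otherwise. For finite bases the isomorphism can be taken \emph{finitary}, that is, continuous on a conull set and with an inverse of the same kind. This is due to Keane and Smorodinsky for $\Z$ \cite{KS} and to Seward in general \cite{S}. Meyerovitch and Spinka have treated countable bases \cite{MS}.

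These theorems do not say how much the isomorphism distorts the Hamming geometry on which Ornstein theory is built. By a \emph{process} we mean a random element of $M^G$, with $M$ countable, whose law is $G$-invariant. If the pair $(x,x')$ is a process, set
$$d(x,x')=\Prob\big(x(1_G)\neq x'(1_G)\big).$$
This is the density of errors in $x'$, and Ornstein's $\bar d$-distance is its infimum over couplings. We ask how large $d(\phi x,\phi x')$ must be in terms of $d(x,x')$ when $\phi$ is an isomorphism.

The constructions for general groups cited above come with no rate. Over $\Z$ one can use the coding radius $R$ of a finitary map, since
$$d(\phi x,\phi x')\le \Prob(R>n)+(2n+1)\,d(x,x').$$
Gabor has constructed isomorphisms with $\E R^\theta<\infty$ for all $\theta<1/2$ (see the introduction of \cite{G}), and these are therefore H\"older of every exponent below $1/3$. This route goes no further: Harvey and Peres showed that $\E R^{1/2}=\infty$ whenever the informations of the two bases have different variances \cite{HP}. Our main theorem reaches every exponent below $1$, over every group and whatever the variances.

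Call a random variable $Z\ge0$ \emph{moderate} if $\|Z\|_p\le Cp^A$ for some $C,A$ and all $p\ge1$. Equivalently, $\E\exp(Z^c)<\infty$ for some $c>0$. Call a base moderate if its information is. Every finite base is moderate.

\begin{thm}\label{thm:main}
Let $G$ be a countably infinite group and let $(L,\lambda)$ and $(K,\kappa)$ be moderate bases of equal entropy. There are equivariant Borel maps $\phi:L^G\to K^G$ and $\psi:K^G\to L^G$, which are mutually inverse finitary isomorphisms of the Bernoulli shifts, and constants $C,A$ with the following property. If $(x,x')$ is a process, $x$ has law $\lambda^G$, and $d(x,x')\le\delta\le1/3$, then
\begin{equation}\label{eq:main}
d(\phi x,\phi x')\le C\,\delta\log^A(1/\delta).
\end{equation}
The same holds for $\psi$ and $\kappa^G$. For finite bases, $A$ is an absolute constant.
\end{thm}

Nothing is assumed about the law of $x'$, so the errors may be chosen by an adversary who sees all of $x$. Together with \cite{B10}, the theorem shows that H\"older regularity creates no new invariants.

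\begin{cor}
Let $G$ be a countably infinite sofic group and let $0<\alpha<1$. Two Bernoulli shifts over $G$ with moderate bases admit an isomorphism that is $\alpha$-H\"older for $d$ in both directions if and only if the bases have equal entropy.
\end{cor}

The factor $\log^A(1/\delta)$ cannot be replaced by a constant, and the hypothesis on the bases cannot be dropped. Let $\Delta(\lambda)$ be the multiplicative group generated by the ratios $\lambda(\ell)/\lambda(\ell')$. Let $x^\delta$ be obtained from $x$ by resampling each coordinate independently with probability $\delta$.

\begin{thm}\label{thm:sharp}
Let $G$ be a countably infinite group, let $(L,\lambda)$ and $(K,\kappa)$ be countable bases of equal entropy, and let $\phi:(L^G,\lambda^G)\to(K^G,\kappa^G)$ be any isomorphism.
\begin{enumerate}
\item[\rm(i)] If $\Delta(\lambda)\not\subseteq\Delta(\kappa)$, then $d(\phi x,\phi x^\delta)/\delta\to\infty$ as $\delta\to0$.
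\item[\rm(ii)] If $G$ is sofic, $K$ is finite, and \eqref{eq:main} holds for all self-joinings of $\lambda^G$, then $(L,\lambda)$ is moderate.
\end{enumerate}
\end{thm}

For a given finite base $\kappa$, part (i) applies to all but countably many finite bases $\lambda$ of the same entropy. It applies for instance to Meshalkin's pair $\lambda=(\frac12,\frac18,\frac18,\frac18,\frac18)$ and $\kappa=(\frac14,\frac14,\frac14,\frac14)$ \cite{Me}.

\subsection*{Outline}
Section \ref{sec:reduce} reduces Theorem \ref{thm:main} to pairs of processes that share a marker process and contain some fair digits. Section \ref{sec:match} constructs matchings that resist errors, and Section \ref{sec:iso} uses them to finish the proof. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}. Section \ref{sec:discuss} traces the origins of the methods and states what is left open.

\section{Reduction to a special case}\label{sec:reduce}

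We write $f\lesssim\delta$ if $f\le C\delta\log^A(1/\delta)$ for all $\delta\le1/3$. The constants $c,C,A$ may change from line to line. In each result below, the exponent $A$ in the conclusion depends only on the exponents in the hypotheses. Each result is applied a bounded number of times, which accounts for the last sentence of Theorem \ref{thm:main}.

We use two standard facts freely. First, if $Z$ is moderate then $\E[Z;E]\lesssim\delta$ for every event $E$ of probability at most $\delta$, by H\"older's inequality with $p=\log(1/\delta)$. Second, the mass transport principle states that $\E\sum_gF(1_G,g)=\E\sum_gF(g,1_G)$ for every equivariant random $F\ge0$.

\begin{defn}
Let $x$ be a process. An equivariant Borel map $\phi$, defined on all configurations, is \emph{stable} at $x$ if it is continuous on a conull set and $d(\phi x,\phi x')\lesssim\delta$, uniformly over all processes $(x,x')$ with $d(x,x')\le\delta$. We write $x\simeq y$ if there is an isomorphism between $x$ and $y$ that is given by a stable map in each direction.
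\end{defn}

Stable maps compose, so $\simeq$ is an equivalence relation. Also $x\simeq(x,\phi x)$ for stable $\phi$, so we may always append a stable function to a process.

Most of our maps are computed by an equivariant procedure that finds $\phi(x)(g)$ by reading coordinates of $x$ one at a time and almost surely halts. It outputs a default symbol if it never halts or if it meets data of probability zero. Let $W(g)$ be the set of sites it reads.

\begin{lem}\label{lem:criterion}
Suppose the sites are equivariantly assigned ranks such that the rank of $1_G$ exceeds $k$ with probability at most $Ce^{-ck}$. Let $N_k$ be the number of $g$ of rank at most $k$ with $1_G\in W(g)$. If $\|N_k\|_p\le C(kp)^A$ for all $k,p\ge1$, then $\phi$ is stable.
\end{lem}

\begin{proof}
The outputs at $g$ agree unless $x$ and $x'$ differ on $W(g)$, the set read for $x$. By mass transport and H\"older's inequality,
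$$d(\phi x,\phi x')\le Ce^{-ck}+\E\big[N_k\,;\,x(1_G)\ne x'(1_G)\big]\le Ce^{-ck}+C(kp)^A\delta^{1-1/p}.$$
Take $p=\log(1/\delta)$ and $k=\lceil p/c\rceil$.
\end{proof}

In particular, suppose the procedure reads $gt_1,gt_2,\ldots$ in a fixed order and the number of sites read has an exponential tail. Taking this number as the rank gives $N_k\le k$, so the map is stable. We call such maps \emph{elementary}.

\begin{defn}\label{defn:related}
Fix an integer $q\ge2$. A \emph{digit} is a uniform element of $\{0,\ldots,q-1\}$. Let $z$ be a process.
\begin{enumerate}
\item[(a)] A \emph{count} on $z$ is a stable $\N$-valued function $a$ of $z$ with $a(1_G)$ moderate. We write $\E a$ for $\E a(1_G)$. The process $z\oplus a$ carries at each site $g$ the symbol $z(g)$ and a string of $a(g)$ new independent digits.
\item[(b)] The process $z$ is \emph{marked} if there are a function $\zeta(g)\in\{0,1\}$ of $z(g)$ and elements $t_1,t_2,\ldots\in G$ such that the $\zeta(t_i)$ are independent and non-constant.
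\item[(c)] A \emph{filling} of $z$ is a process $x$ whose coordinates, given $z$, are independent with laws $P_{z(g)}$. We require that $\iota_x(g)=-\log_qP_{z(g)}(x(g))$ satisfy
$$\E[\iota_x(g)^p\mid z]^{1/p}\le s(g)\,p^A\qquad(p\ge1)$$
for some moderate function $s(g)\ge1$ of $z(g)$.
\end{enumerate}
Two mixing processes are \emph{related} if they are $\simeq$-equivalent to $(z,x)\oplus a$ and $(z,y)\oplus b$ respectively, where $z$ is marked, $x$ and $y$ are fillings of $z$, and the counts $a$ on $(z,x)$ and $b$ on $(z,y)$ satisfy
\begin{equation}\label{eq:balance}
\E a>0,\qquad\E b>0,\qquad\E a+\E\iota_x=\E b+\E\iota_y.
\end{equation}
\end{defn}

In Section \ref{sec:iso} we show that related processes are $\simeq$-equivalent. The next proposition is what makes this sufficient.

\begin{prop}\label{prop:chain}
Assume that $G=\Z$, or that $G$ has a finite subgroup $\Gamma$ with $|\Gamma|\ge3$. Then any two Bernoulli shifts over $G$ with moderate bases of equal positive entropy are joined by a chain of at most three related pairs.
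\end{prop}

\begin{proof}
Name two letters in each base $0$ and $1$.

\emph{The case $G=\Z$.} Take $q=2$. For $k\ge2$ call the two words $0^k1011$ and $0^k1101$ \emph{markers}. Each has probability $\lambda(0)^{k+1}\lambda(1)^3$, and two occurrences of markers never overlap. Hence the law of the set of sites where a marker begins depends only on $k$ and on this probability.

Let $z(g)$ record whether a marker begins at $g$ and, if so, the length $\ell$ of the gap before the next marker. Then $z$ is marked and $\ell$ has an exponential tail. At each such $g$ place one digit, saying which marker occurs, and let $x(g)$ be the word in the following gap. Given $z$, these data are independent, and the digits are fair. The value $\iota_x(g)$ is at most the sum of $-\log_2\lambda$ over the letters of the gap. Given also the positions of the letters $0$ and $1$, the other letters are i.i.d. So $x$ is a filling, with $s=C(1+\ell)$.

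The recodings between the Bernoulli shift and $(z,x)\oplus a$ are elementary. The Kolmogorov--Sinai entropy of $(z,x)\oplus a$, in bits, is $h(z)+\E a+\E\iota_x$. Therefore two shifts of equal entropy are related whenever their markers have equal probability.

Now choose $t<1$ with $t>\max(\lambda(0),\kappa(0))$ and $\sH(t,1-t)<\sH(L,\lambda)$. Set $\mu(0)=t$ and define $\mu(1)$ and $\mu(1')$ by
$$t^{k+1}\mu(1)^3=\lambda(0)^{k+1}\lambda(1)^3,\qquad t^{k+1}\mu(1')^3=\kappa(0)^{k+1}\kappa(1)^3.$$
Both tend to $0$ as $k\to\infty$. So for large $k$ we can split the remaining mass into finitely many atoms to obtain a base $\mu$ of entropy $\sH(L,\lambda)$. Its shift is related to both given shifts.

\emph{The case of a finite subgroup.} Take $q=|\Gamma|$. Let $\mu$ be a $\Gamma$-invariant moderate measure on a countable $\Gamma$-set $\Omega$. Let $\omega_\mu$ be the process in $\Omega^G$ that satisfies $\omega_\mu(g\gamma)=\gamma^{-1}\cdot\omega_\mu(g)$, has marginal $\mu$, and is independent on distinct cosets $g\Gamma$. It is mixing. For $\mu=\lambda^\Gamma$ it is the Bernoulli shift, up to a block code in each direction.

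Suppose $\Omega$ has two free orbits $O$ and $O'$. Fix $o\in O$, and let $\zeta(g)=1$ when $\omega_\mu(g)=o$. The law of $\zeta$ depends only on $\mu(O)$. Choose $t_1,t_2,\ldots$ in distinct double cosets $\Gamma t_i\Gamma$. For a coset $g\Gamma$, consider the event that exactly one $h\in g\Gamma$ has $\zeta(ht_i)=1$. These events are independent for different $i$, and each has probability at least $\mu(o)(1-\mu(O))^{q-1}$. The first one that occurs selects a representative $h$ of the coset, and this selection is elementary.

Let $z(g)$ record $\zeta(g)$, and also whether $g$ represents a coset on which $\zeta$ vanishes. At these representatives the values of $\omega_\mu$ are i.i.d.\ given $z$, with law $\mu(\cdot\mid\Omega\setminus O)$. Let $x$ record these values with $O'$ collapsed to one symbol. Where that symbol occurs, use one digit to name the point of $O'$. This gives $\omega_\mu\simeq(z,x)\oplus a$ with $\E a>0$, and $\E a+\E\iota_x$ is determined by $\sH(\mu)$ and $\mu(O)$. Thus $\omega_\mu$ and $\omega_{\mu'}$ are related whenever $\sH(\mu)=\sH(\mu')$, each space has at least two free orbits, and some free orbit of one has the same mass as some free orbit of the other.

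Since $|\Gamma|\ge3$, the patterns in $\{0,1\}^\Gamma$ with a single $1$, and those with a single $0$, form two free orbits of $L^\Gamma$. Form $\mu_1$ from $\lambda^\Gamma$ by replacing the two constant patterns $0^\Gamma$ and $1^\Gamma$ with a free orbit of mass $\epsilon$ and finitely many fixed points. Keep the total mass and the entropy unchanged. This is possible for all small $\epsilon$: a single fixed point gives too little entropy, and splitting it raises the entropy continuously and without bound. Form $\mu_2$ from $\kappa^\Gamma$ in the same way, with the same $\epsilon$. The required chain is $\lambda^\Gamma,\mu_1,\mu_2,\kappa^\Gamma$.
\end{proof}

\section{Matchings that resist errors}\label{sec:match}

A configuration $(a,b)\in(\N^2)^G$ has \emph{red slots} $(g,j)$ for $1\le j\le a(g)$ and \emph{blue slots} $(g,j)$ for $1\le j\le b(g)$. We call $j$ the index of the slot.

\begin{lem}\label{lem:match}
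Let $(a,b)$ be a mixing process with $a(1_G)$ and $b(1_G)$ moderate and of equal mean. There is an equivariant Borel rule assigning to every configuration a partial matching of red slots with blue slots, such that:
\begin{enumerate}
\item[\rm(i)] almost surely every slot of $(a,b)$ is matched, and its partner is determined by finitely many coordinates;
\item[\rm(ii)] if $d((a,b),(a',b'))\le\delta$, then the expected number of slots of $(a,b)$ at $1_G$ that do not have the same partner in $(a',b')$ is $\lesssim\delta$.
\end{enumerate}
The constants in {\rm(ii)} depend only on the constants in the definition of moderate.
\end{lem}

\begin{proof}
We match in steps. A slot is \emph{free} if it is present and not yet matched. Step $i$ is specified by indices $j_i,j_i'$ and an element $s_i\in G$. For every $g$ it \emph{examines} the pair consisting of the red slot $(g,j_i)$ and the blue slot $(gs_i,j_i')$, and matches them if both are free. Let $\rho_i$ be the expected number of free red slots at $1_G$ after step $i$. It is also the expected number of free blue slots. If $\rho_i=0$ we stop.

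\emph{Choice of the steps.} Choose $j_i$ to maximize the probability $p_i$ that the red slot $(1_G,j_i)$ is free before step $i$. Choose $j_i'$ and $p_i'$ likewise for blue.

A \emph{trail} consists of times $i_1<\cdots<i_\ell$ and slots $\sigma_0,\ldots,\sigma_\ell$, with $\sigma_0$ at $1_G$, such that step $i_t$ examines $\{\sigma_{t-1},\sigma_t\}$. There are at most two trails with given times. A trail is \emph{open} if for each $t\ge1$ the slot $\sigma_t$ is free just before step $i_t$. We choose $s_i$ so that
\begin{equation}\label{eq:steps}
\rho_i\le\rho_{i-1}-\tfrac12p_ip_i'
\qquad\text{and}\qquad
\Prob(\text{the trail is open})\le\prod_{t=1}^\ell2\rho_{i_t-1}
\end{equation}
for every trail with $i_\ell=i$. To see that this is possible, note that such a trail is open when two events occur. One concerns the earlier times and does not involve $s_i$. The other is the translate by $hs_i^{\pm1}$, for a fixed $h$, of a fixed event of probability at most $\rho_{i-1}$. There are finitely many trails to consider. So by mixing and induction, \eqref{eq:steps} holds for all but finitely many choices of $s_i$.

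\emph{Rate of matching.} Fix $\delta\le1/3$. Choose $J\le C\log^A(1/\delta)$ so that the expected number of slots of each color at $1_G$ with index above $J$ is at most $\delta/2$. As long as $\rho_{i-1}>\delta$ we have $p_i,p_i'\ge\rho_{i-1}/(2J)$. Hence $1/\rho_i\ge1/\rho_{i-1}+1/(8J^2)$, and so $\rho_i\le8J^2/i$. Thus there is a first $n$ with $\rho_n\le\delta$, and $n\le1+8J^2/\delta$. Since each step has finite range, this proves (i).

For (ii) we may assume $n\ge1$. The bounds just obtained give
$$\Lambda:=\sum_{i<n}2\rho_i\le C\log^A(1/\delta).$$
For $i\le n$ we also have $\Prob(a(1_G)\ge j_i)\ge\delta/(2J)$, and similarly for $b$. So the first $n$ steps only examine slots of index at most some $J'\le C\log^A(1/\delta)$. We ignore all other slots.

\emph{Comparison of two runs.} Run the first $n$ steps on both $(a,b)$ and $(a',b')$. Place a token on each slot that is free in exactly one of the two runs. Initially the expected number of tokens at $1_G$ is at most $2J'\delta$. An examined pair that is matched in both runs, or in neither, does not affect the tokens. If it is matched in exactly one run, there are two possibilities.
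\begin{itemize}
\item Both slots carried tokens. Then both tokens disappear.
\item One slot carried a token and the other was free in both runs. Then the token moves to the other slot.
\end{itemize}
So no token is ever created, and every pair matched in just one run can be charged to a move or a disappearance. Moreover, a token that starts at $1_G$ and moves $\ell$ times follows a trail that is open for $(a,b)$.

Take $\ell=\lceil e^2\Lambda+\log(n/\delta)\rceil$. By \eqref{eq:steps}, the probability that some trail with $\ell$ times, all at most $n$, is open is at most
$$2\Lambda^\ell/\ell!\le2e^{-\ell}\le2\delta/n.$$
Outside this event each token starting at $1_G$ is charged at most $\ell$ times. It is never charged more than $n$ times. By mass transport, the expected number of pairs per site matched in just one run is at most $2J'\delta\ell+4J'\delta\lesssim\delta$. Adding $2\rho_n\le2\delta$ for the slots of $(a,b)$ that are still free proves (ii).
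\end{proof}

\begin{cor}\label{cor:counts}
If $z$ is mixing and $a,b$ are counts on $z$ with $\E a=\E b$, then $z\oplus a\simeq z\oplus b$.
\end{cor}

\begin{proof}
Append $a$ and $b$ to $z$, and move each digit from its red slot to the blue partner, using a default digit where none is available. An output symbol can change only if its own site is corrupted, or one of its slots changes partner, or one of its digits comes from a corrupted site. The last event has probability at most $\E[a(1_G);\,1_G\text{ is corrupted}]\lesssim\delta$. The inverse map uses the same matching.
\end{proof}

Suppose $z$ is also marked. Subdivide $[0,1]$ repeatedly in the proportions given by the law of $\zeta$, and follow the subdivision according to $\zeta(gt_1),\zeta(gt_2),\ldots$. This produces a uniform variable $\Theta_g\in[0,1]$. The first $i$ symbols confine it to an interval of length at most $\theta^i$, for a fixed $\theta<1$. Hence, for $r\ge0$, the functions
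$$\lfloor r\rfloor+\mathbf 1\big[\Theta_g<r-\lfloor r\rfloor\big]
\qquad\text{and}\qquad
k(g)=\lfloor\log_2(1/\Theta_g)\rfloor$$
are elementary. The first is a count of mean $r$, and we write $z\oplus r$ for the process it defines. We call the second the \emph{height} of $g$. It equals $k$ with probability $2^{-k-1}$.

\begin{cor}\label{cor:forest}
If $z$ is mixing and marked, then there is a forest on $G$ in which every site of height $k$ has a parent of height $k+1$ and, if $k\ge1$, two ordered children of height $k-1$. The map recording at each site its height and the relative positions of its neighbors is stable.
\end{cor}

\begin{proof}
For each $k$ apply Lemma \ref{lem:match}, with one red slot at each site of height $k$ and two blue slots at each site of height $k+1$. The constants do not depend on $k$. Sum the bound (ii) over $k\le\log_2(1/\delta)$. The sites of larger height have density at most $\delta$.
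\end{proof}

\section{The isomorphism theorem}\label{sec:iso}

We need a form of the Keane--Smorodinsky marriage lemma. Given a coupling, we say that a value of one variable \emph{determines} another variable if it is compatible with only one value of it in the support.

\begin{lem}\label{lem:marriage}
Let $U$ and $R$ be finite sets with uniform measure. Let $(V,\nu)$ be a countable probability space with $\nu(\eta)\le q/|U|$ for all $\eta$, and set $\epsilon=\nu\{\eta:\nu(\eta)<1/|U|\}$. Let $\pi$ be a coupling of $U$ and $V$. Then there is a coupling of $(\xi,t)\in U\times R$ with $(\eta,t')\in V\times R$, each with its product law, such that:
\begin{enumerate}
\item[\rm(i)] $(\xi,\eta)$ lies in the support of $\pi$;
\item[\rm(ii)] $(\xi,t)$ determines $\eta$ with probability at least $1-\epsilon-2/|R|$;
\item[\rm(iii)] $(\eta,t')$ determines $\xi$ with probability at least $1-q/|R|$.
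\end{enumerate}
\end{lem}

\begin{proof}
The couplings supported in the support of $\pi$ form a compact convex set. Let $(\xi,\eta)$ be distributed according to an extreme point. Its support is a bipartite graph without cycles, since mass could be shifted around a cycle in either direction. So every finite $V'\subseteq V$ meets at most $|U|+|V'|$ edges.

Call $\eta$ heavy if $\nu(\eta)\ge1/|U|$. At most $2|U|$ edges meet heavy points. Given $\xi$, lay out the conditional law of $\eta$ as consecutive subintervals of $[0,1]$, heavy points first. Lay out $R$ as equal subintervals, and couple $t$ with $\eta$ through a uniform point of $[0,1]$. A value of $t$ can fail to determine $\eta$ only if its interval contains the right endpoint of a heavy interval in its interior, or is covered by intervals that are not heavy. Averaging over $\xi$ gives (ii).

Construct $t'$ given $\eta$ in the same way, conditionally independently of $t$. At most $\deg(\eta)-1$ values of $t'$ fail to determine $\xi$. Since $\sum_\eta(\deg(\eta)-1)\le|U|$, this gives (iii).
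\end{proof}

The next proposition says that any positive density of digits is enough to convert a filling into digits, with no loss.

\begin{prop}\label{prop:convert}
Let $x$ be a filling of a marked process $z$, with $(z,x)$ mixing. Then for every $r>0$,
$$(z,x)\oplus r\ \simeq\ z\oplus(r+\E\iota_x).$$
\end{prop}

\begin{proof}
Append the forest of Corollary \ref{cor:forest} to $z$. Let $T_v$ consist of $v$ and its descendants. Fix a large integer $k_0\ge5$, and call the sites of height at least $k_0$ \emph{nodes}. Sums over $u\prec v$ run over the children of $v$ that are nodes. Set $B_v=T_v$ if $k(v)=k_0$, and $B_v=\{v\}$ if $k(v)>k_0$. These sets partition $G$. All quantities attached to nodes are taken to be $0$ at other sites.

\emph{Step 1: two counts.} For a node $v$ put
$$I_v=\sum_{g\in B_v}\iota_x(g),\qquad h_v=\E[I_v\mid z],\qquad\sigma_v^2=\sum_{g\in B_v}s(g)^2.$$
Let $A$ be the exponent in the definition of the filling. By the Marcinkiewicz--Zygmund inequality, given $z$ we have $\|I_v-h_v\|_p\le Cp^{A+1/2}\sigma_v$ for $p\ge2$. Hence
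$$\Prob(I_v-h_v>\sigma_vt\mid z)\le C\exp\big(-t^{1/(A+1)}\big).$$
Set $Y_v=(I_v-h_v-\sigma_v^{3/2})_+$, and fix $c=1/(4A+4)$ for the rest of this proof. Since $\sigma^{1/2}+t/\sigma\ge t^{1/3}$ for all $\sigma,t>0$, we obtain
$$\E[\exp(Y_v^c)\mid z]\le C_0,$$
where $C_0$ does not depend on $k_0$. Writing $k=k(v)$, define
$$n(v)=\big\lceil h_v+\sigma_v^{3/2}+k^{5/c}\big\rceil,\qquad m(v)=k^2+2.$$

We will trade $n(v)$ digits for the values of $x$ on $B_v$, and return the change as $e(v)$ digits. Define, working upward,
\begin{gather*}
\Sigma_v=\sum_{u\in T_v}\big(n(u)-I_u\big),\qquad
M_v=\max\Big(\lfloor\Sigma_v\rfloor,\ \sum_{u\prec v}M_u\Big),\\
e(v)=M_v-\sum_{u\prec v}M_u,\qquad D_v=M_v-\Sigma_v.
\end{gather*}
Thus $D_v>-1$, and a positive value of $D_v$ is a debt passed to the parent. We have
\begin{equation}\label{eq:change}
e(v)=n(v)-I_v+D_v-\sum_{u\prec v}D_u.
\end{equation}
If $e(v)>0$ then $D_v\le0$. It follows that $0\le e(v)\le n(v)+2$, and that
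$$D_v^+\le(Z_v-k^{5/c})_+,\qquad\text{where }Z_v=Y_v+\sum_{u\prec v}D_u^+.$$

We claim that for large $k_0$ and every node $v$, of height $k$,
\begin{equation}\label{eq:debt}
\E\big[\exp((D_v^+)^c/k)\mid z\big]\le2
\qquad\text{and}\qquad
\Prob(D_v>0\mid z)\le4C_0e^{-k^3}.
\end{equation}
Assume this for the nodes $u\prec v$. The terms of $Z_v$ are independent given $z$, and $t\mapsto t^c$ is subadditive. So $\E[\exp(Z_v^c/(k-1))\mid z]\le4C_0$. Since $\frac1{k-1}-\frac1k\ge k^{-2}$, we get
$$\E\big[\exp(Z_v^c/k)\,;\,Z_v>k^{5/c}\mid z\big]\le4C_0e^{-k^3},$$
and both parts of \eqref{eq:debt} follow.

The functions $n$, $m$ and $e$ are moderate, because $s$ and the height are moderate and $|B_v|$ is bounded. Their values at $v$ are computed by reading $T_v$. So they are stable by Lemma \ref{lem:criterion}, with the height as the rank. Thus $n+m$ is a count on $z$, and $e+m$ is a count on $(z,x)$.

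By \eqref{eq:debt}, $D$ is integrable. Applying mass transport to \eqref{eq:change} gives
\begin{equation}\label{eq:mean}
\E e=\E n-\E h=\E n-\E\iota_x.
\end{equation}
Nodes have density $2^{-k_0}$ and $\E\sigma^2=\E s^2$, so $\E\sigma^{3/2}\le(\E s^2)^{3/4}2^{-k_0/4}$. Hence $\E(e+m)\to0$ as $k_0\to\infty$, and we may assume $\E(e+m)\le r$. It now suffices to prove
\begin{equation}\label{eq:goal}
z\oplus(n+m)\simeq(z,x)\oplus(e+m)
\end{equation}
by an isomorphism preserving $z$. Indeed, we can then carry along unchanged a further count on $z$ of mean $r-\E(e+m)$, and conclude by \eqref{eq:mean} and Corollary \ref{cor:counts}.

\emph{Step 2: couplings on subtrees.} Condition on $z$. On either side of \eqref{eq:goal}, call the last $m(v)$ digits at $v$ the \emph{register} of $v$. Let $U_v$ and $V_v$ be the probability spaces of all data in $T_v$ other than the register of $v$, on the left and right sides respectively. Then $U_v$ is uniform, and a point of $V_v$ has probability $q^{-D_v}/|U_v|$.

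Working upward, we construct a coupling $\pi_v$ of all the data in $T_v$ on the two sides. Take the product of the $\pi_u$ for $u\prec v$, and extend it in any way to a coupling of $U_v$ and $V_v$. Apply Lemma \ref{lem:marriage} to it, with the registers of $v$ as $R$, and call the result $\pi_v$. We let these choices depend only on the ordered tree $T_v$ labeled by $z$, so they are equivariant and Borel. The support of $\pi_v$ projects into the support of $\pi_u$ for every node $u\in T_v$.

Say that $v$ \emph{succeeds} if the left data in $T_v$ determine the point of $V_v$ under $\pi_v$, and that it \emph{fails} otherwise. By Lemma \ref{lem:marriage} and \eqref{eq:debt}, a node of height $k$ fails with probability at most
$$4C_0e^{-k^3}+2q^{-k^2-2}\le2^{-k^2}.$$
Nodes of equal height fail independently. So almost surely each site $g$ has a lowest strict ancestor $g^*$ that is a successful node. Define the output of $\phi$ at $g$ to be the value determined by the left data in $T_{g^*}$. Define $\psi$ in the same way with the sides exchanged. The same bound on failure holds for $\psi$.

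For each $k\ge k_0$, take the product of the $\pi_v$ over the nodes of height $k$ and extend it to a coupling of the two sides on all of $G$. These couplings have fixed marginals, so they have a weak limit point. Under the limit, the data in every $T_v$ lie in the support of $\pi_v$. Hence the right side is the image of the left under $\phi$, and the left is the image of the right under $\psi$. So $\phi$ and $\psi$ are mutually inverse isomorphisms.

\emph{Step 3: stability.} We treat $\phi$; the argument for $\psi$ is identical. Its output at $g$ is computed by reading $T_{g^*}$. Let the rank of $g$ be $k(g^*)$. For $k\ge k_0$, the rank exceeds $k$ only if $k(g)\ge k$ or the ancestor of $g$ at height $k$ fails. This has probability at most $2^{-k}+2^{-k^2}$.

Condition on $z$ and fix a node $w$. Let $F_w$ be the set of nodes $v\in T_w\setminus\{w\}$ such that $v$ and all nodes strictly between $v$ and $w$ fail. At most $2^{k_0+1}(|F_w|+1)$ sites $g$ have $g^*=w$.

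If $|F_w|\ge t$, then some subtree rooted at $w$ consists of $w$ and $t$ failed nodes. There are at most $4^{t+1}$ candidates for this subtree. Because $\sum_{k\ge k_0}k^{-2}\le1/(k_0-1)$, each candidate has, for some $k$, at least $(k_0-1)t/k^2$ of its $t$ nodes at height $k$. These all fail with probability at most $2^{-(k_0-1)t}$. Therefore
$$\Prob(|F_w|\ge t\mid z)\le4^{t+1}2^{-(k_0-1)t}\le4\cdot4^{-t}.$$

Finally, if $g$ has rank at most $k$ and reads $1_G$, then $g^*$ is one of the at most $k+1$ sites of height at most $k$ whose subtree contains $1_G$. So $\|N_k\|_p\le Ckp$, and Lemma \ref{lem:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the entropy is positive. With the notation of Definition \ref{defn:related}, Corollary \ref{cor:counts}, Proposition \ref{prop:convert} and \eqref{eq:balance} give
$$(z,x)\oplus a\ \simeq\ z\oplus(\E a+\E\iota_x)\ =\ z\oplus(\E b+\E\iota_y)\ \simeq\ (z,y)\oplus b.$$
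So by Proposition \ref{prop:chain} the theorem holds for $\Z$, and for every group with a finite subgroup of order at least $3$.

This includes every infinite torsion group. Such a group either has an element of order at least $3$, or has exponent $2$. In the second case it is abelian and contains a subgroup of order $4$.

Otherwise $G$ has an element $u$ of infinite order. Following Stepin \cite{St}, apply the maps for $\Z$ along every coset $g\langle u\rangle$. This gives mutually inverse finitary isomorphisms. The restriction of a process $(x,x')$ to $\langle u\rangle$ is a process over $\Z$ with the same value of $d$, so \eqref{eq:main} is inherited.
\end{proof}

\section{Sharpness}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) For $k\in K$ let $f_k$ be the indicator of the event $\phi(x)(1_G)=k$. Let $f_k=\sum_Sf_{k,S}$ be its orthogonal (Hoeffding) decomposition over finite sets $S\subseteq G$, and put $w_S=\sum_k\|f_{k,S}\|_2^2$. Then
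$$\frac{d(\phi x,\phi x^\delta)}{\delta}=\sum_Sw_S\,\frac{1-(1-\delta)^{|S|}}{\delta}\ \longrightarrow\ \sum_S|S|\,w_S\qquad(\delta\to0)$$
by monotone convergence. Resampling only the coordinate $g$ changes $\phi(x)(1_G)$ with probability $\sum_{S\ni g}w_S$. So by mass transport, the limit is the expected number of outputs that change when $x(1_G)$ alone is resampled.

Suppose this is finite. Fix $\ell,\ell'\in L$, and let $\tau$ be the map on $\{x:x(1_G)=\ell\}$ that replaces this symbol by $\ell'$. Almost surely $\phi(\tau x)$ and $\phi(x)$ differ at only finitely many sites. Hence there are a finite $F\subseteq G$, patterns $u,u'\in K^F$, and a set $E$ of positive measure on which $\phi(\tau x)$ is obtained from $\phi(x)$ by replacing $u$ with $u'$. Comparing the measures of $E$, $\tau E$ and their images gives
$$\frac{\lambda(\ell')}{\lambda(\ell)}=\frac{\kappa^F(u')}{\kappa^F(u)}\in\Delta(\kappa).$$
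Thus $\Delta(\lambda)\subseteq\Delta(\kappa)$.

(ii) We use Bowen's theorem that over a sofic group, every generating partition of a Bernoulli shift of finite base entropy has Shannon entropy at least that of the base \cite{B10}.

Let $B=\{\ell:-\log\lambda(\ell)>t\}$ and $\delta=\lambda(B)$. We may assume $0<\delta\le1/3$. Form $x'$ from $x$ by resampling each symbol that lies in $B$, independently, from $\lambda(\cdot\mid B)$. Then $(x,x')$ is a self-joining with $d(x,x')\le\delta$. It is itself a Bernoulli shift, whose base has finite entropy
$$\sH(L,\lambda)+\delta\,\sH\big(\lambda(\cdot\mid B)\big)\ \ge\ \sH(L,\lambda)+\delta\big(t-\log(1/\delta)\big).$$
The pair $(\phi(x)(1_G),\phi(x')(1_G))$ defines a generating partition of this shift. By \eqref{eq:main} and Fano's inequality, its entropy exceeds $\sH(K,\kappa)$ by an amount $\lesssim\delta$. Since the two bases have equal entropy, we get $t\le C\log^A(1/\delta)$. That is, $\lambda(B)\le\exp(-(t/C)^{1/A})$ for all large $t$, so $(L,\lambda)$ is moderate.
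\end{proof}

\section{A comparative discussion of the proof}\label{sec:discuss}

The reduction in Section \ref{sec:reduce} follows a known pattern. Passing through intermediate bases that share a marker is due to Keane and Smorodinsky \cite{KS}. Working over a common factor for a general group is due to Bowen \cite{B12}. Taking a free orbit of patterns on a finite subgroup as the marker is Seward's idea \cite{S}. We allow intermediate processes that are independent only across cosets, so a subgroup of order $3$ is enough and the Burnside-type results used in \cite{S} are not needed.

After the reduction, Bowen and Seward arrange sites into copies of $\Z$ and apply an isomorphism theorem along them. We do not, and Theorem \ref{thm:main} uses neither Ornstein's theorem nor that of Keane and Smorodinsky. The difficulty with blocks of consecutive sites is that a block of length $N$ has an information imbalance of order $\sqrt N$, all of which may be disturbed by one error in its markers. We therefore separate two tasks.

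The first task, in Proposition \ref{prop:convert}, is to convert symbols to digits on a tree. The number of digits is allowed to fluctuate, so that almost nothing is left to carry from one height to the next. The nested couplings there come from \cite{KS}, and carrying fractional digits up a tree is reminiscent of P\u atra\c scu's succinct representations \cite{P}.

The second task is to move the fluctuating supply of digits, which is already the idea of Meshalkin's code \cite{Me}. In Lemma \ref{lem:match} we do this with fixed translations, which no error can disturb. The observation that a discrepancy can move but never multiply is familiar from coupled particle systems. It also underlies the assignment algorithms with polylogarithmic switching cost of Berger, Kuszmaul, Polak, Tidor and Wein \cite{BKPTW}.

A related question for finite blocks, compression whose output depends smoothly on the input, was studied by Montanari and Mossel \cite{MM}. The group $\Delta$ in Theorem \ref{thm:sharp}(i) is Krieger's obstruction to finite expected coding time \cite{K}.

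Theorems \ref{thm:main} and \ref{thm:sharp} settle which H\"older exponents can be achieved for all pairs of finite bases. They do not give the exact modulus of continuity. When the groups $\Delta$ differ, we have shown only that the best factor multiplying $\delta$ is unbounded and at most polylogarithmic in $1/\delta$. We have also not classified the pairs that admit a bi-Lipschitz isomorphism.

\end{document}
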